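\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathcal}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tw}{\operatorname{tw}}

\begin{document}

\title[The stability conjecture in H\"older topologies]{The stability conjecture in H\"older topologies for symplectic maps and geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider structural stability in topologies that are too fine for Franks' lemma. We show that a smooth symplectic diffeomorphism of a closed manifold of any dimension is Anosov if it is $C^r$-structurally stable for some $r<1+\frac1{200}$. We also show that the geodesic flow of a closed surface is Anosov if it is structurally stable under $C^r$-perturbations of the metric for some $r<\frac52$. These statements were known for $r=1$ and $r=2$, respectively. Both proofs rest on a substitute for Franks' lemma in which the periodic orbit is allowed to move. As an application, every metric on $S^2$ can be $C^r$-approximated, for $r<\frac52$, by one with an elliptic closed geodesic.
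\end{abstract}

\maketitle

\section{Introduction and statements.}

Let $(M,\omega)$ be a closed connected symplectic manifold and let $\Diff_\omega(M)$ be the group of its $C^\infty$ symplectic diffeomorphisms. For a real number $r\ge1$ we give it the $C^r$-topology, defined by the H\"older norms when $r$ is not an integer. A map $f\in\Diff_\omega(M)$ is {\it $C^r$-structurally stable} if all the maps in some $C^r$-neighborhood of $f$ in $\Diff_\omega(M)$ are topologically conjugate to $f$. We write $\m F^r(M,\omega)$ for the $C^r$-interior of the set of maps whose periodic points are all hyperbolic.

There are parallel notions for the $C^\infty$ riemannian metrics on a closed connected manifold $M$, with $r\ge2$. A metric is {\it $C^r$-structurally stable} if the geodesic flows of all the metrics in a $C^r$-neighborhood of it are orbit equivalent. We write $\m G^r(M)$ for the $C^r$-interior of the set of metrics whose closed geodesics are all hyperbolic. Each of these conditions becomes weaker as $r$ grows.

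The {\it stability conjecture} of J. Palis and S. Smale \cite{PS} predicts that, for every $r$, structural stability forces the non-wandering set to be hyperbolic. For the systems above, which preserve a volume, this means that they are Anosov. R. Ma\~n\'e \cite{M88} proved the conjecture for general diffeomorphisms when $r=1$, and S. Newhouse \cite{N} had proved the symplectic version, also for $r=1$. For geodesic flows the corresponding case is $r=2$. It was settled by G. Contreras and F. Oliveira on the sphere \cite{CO}, and by Contreras and M. Mazzucchelli on all surfaces \cite{CM}.

In finer topologies Franks' perturbation lemma \cite{F} is false, and the classical closing lemma does not apply; see \cite{P,Go} for discussions. The smooth closing lemma of \cite{CPZ} is restricted to surfaces. The positive results in \cite{T,CoP} assume quantitative forms of shadowing or of stability. We make no use of the preprint \cite{Ga}, which announces $C^r$ statements for general vector fields.

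We prove both conservative versions of the conjecture in a range of finer topologies.

\begin{thm}\label{A}
Let $(M,\omega)$ be a closed connected symplectic manifold of any dimension and let $1\le r<1+\frac1{200}$. For $f\in\Diff_\omega(M)$ the following are equivalent:
\begin{itemize}
\item[(a)] $f$ is $C^r$-structurally stable,
\item[(b)] $f\in\m F^r(M,\omega)$,
\item[(c)] $f$ is Anosov.
\end{itemize}
\end{thm}

\begin{thm}\label{B}
Let $M$ be a closed connected surface and let $2\le r<\frac52$. For a smooth metric $g$ on $M$ the following are equivalent:
\begin{itemize}
\item[(a)] $g$ is $C^r$-structurally stable,
\item[(b)] $g\in\m G^r(M)$,
\item[(c)] the geodesic flow of $g$ is Anosov.
\end{itemize}
\end{thm}

The systems are smooth and only the topology is H\"older. We do not claim that the exponents are sharp. Our method does not reach the next integer, $r=2$ for maps and $r=3$ for metrics.

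We follow the scheme that J. A. G. Miranda \cite{Mi} applied to magnetic flows, after Ma\~n\'e \cite{M82} and Contreras and G. Paternain \cite{CP}. One proves a Franks' lemma within the allowed class of perturbations, with constants independent of the period, and deduces that stably hyperbolic closed orbits are uniformly hyperbolic. In those works the perturbation vanishes along the orbit. Its support must then be thinner than the gaps between the strands of the orbit, and this rules out H\"older estimates.

Here we let the orbit move. We use nearly convex perturbations with very small gradient, so that nearby strands are all twisted in the same direction and need not be separated. Brouwer's theorem then places the perturbation on the orbit that it produces. The resulting substitute for Franks' lemma is proved in section \ref{s-franks}. It shows that the closure of the periodic orbits is hyperbolic, for maps if $r<\frac32$ (theorem \ref{hyp-map}) and for geodesic flows of any dimension if $r<\frac52$ (theorem \ref{hyp-geo}). The case $r=2$ of the latter is due to Contreras \cite{C}. In section \ref{s-map} we show that for maps this hyperbolic set is the whole manifold, by closing short pseudo-orbits and using a random perturbation to produce them. For geodesic flows on surfaces, treated in section \ref{s-geo}, that last step is supplied by \cite{CM}.

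Several ingredients come from elsewhere. Measuring hyperbolicity by the inverse of a difference operator goes back to Mather \cite{Ma}, and to \cite{AMB} in the self-adjoint setting. We use the Combes--Thomas estimate \cite{CT} and the Birman--Schwinger principle. Prescribing the derivative of a small function on a small set is the theme of \cite{Al}. The change of measure in lemma \ref{expand} is modeled on Schenker's work on random band matrices \cite{S}, and the gluing that follows it is a finite time form of Katok's closing argument \cite{K}.

\smallskip

Theorem \ref{B} has an application to a problem of Poincar\'e and Herman, whose history is told in \cite{CO}. A closed geodesic on a surface is {\it elliptic} if its linearized Poincar\'e map has non-real eigenvalues. Such geodesics persist under perturbation, and surfaces with $\chi(M)\ge0$ carry no Anosov geodesic flow. Hence theorems \ref{B} and \ref{KT} give the following statement, which was proved for $r=2$ in \cite{CO,CM}.

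\begin{prop}
Let $M$ be a closed connected surface with $\chi(M)\ge0$ and let $2\le r<\frac52$. The metrics with an elliptic closed geodesic form a $C^r$-open and $C^r$-dense set, and no metric on $M$ is $C^r$-structurally stable.
\end{prop}

\section{Preliminaries: generic properties and periodic sequences}

We first list the published results that will be needed. A closed orbit is {\it non-degenerate} if $1$ is not an eigenvalue of its linearized Poincar\'e map.

\begin{thm}\label{KS}
{\rm(a) \cite{R}} The maps whose periodic orbits, and their iterates, are non-degenerate are $C^\infty$-dense in $\Diff_\omega(M)$.

{\rm(b) \cite{CP}} The {\rm Kupka--Smale} metrics are $C^\infty$-dense. These are the metrics whose closed geodesics, and their iterates, are non-degenerate, and for which stable and unstable manifolds of hyperbolic closed orbits meet transversally.
\end{thm}

\begin{thm}\label{CM}\cite[theorem D]{CM}
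If $g$ is a Kupka--Smale metric on a closed connected surface and the closure of the closed orbits of its geodesic flow is a hyperbolic set, then the flow is Anosov.
\end{thm}

\begin{thm}\label{KT}\cite{KT,CP}
Let $\gamma$ be a prime closed geodesic of a surface $(M,g)$, with linearized Poincar\'e map $A$, and let $\m V$ be a $C^\infty$-neighborhood of $g$. Every matrix of $SL(2,\R)$ close enough to $A$ is the linearized Poincar\'e map of $\gamma$ for some metric in $\m V$.
\end{thm}

\begin{thm}\label{Nai}\cite{Na}
If two smooth area preserving germs of $(\R^2,0)$ with elliptic linear parts are topologically conjugate, then their linear parts have the same eigenvalues.
\end{thm}

On $\R^{2n}$ we use $J=\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$, the symplectic form $\langle J\xi,\eta\rangle$ and the hamiltonian fields $J\nabla H$. If $a=y-\frac12Jp$ and $b=y+\frac12Jp$, and likewise with primes, then
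\begin{equation}\label{mid}
\langle Jb,b'\rangle-\langle Ja,a'\rangle=\langle y,p'\rangle-\langle p,y'\rangle .
\end{equation}
Given symplectic matrices $A_i$, $i\in\Z/N\Z$, define an operator on the euclidean space $(\R^{2n})^N$ by
$$(Ly)_i=y_i-A_{i-1}y_{i-1}.$$
It is invertible exactly when $1$ is not an eigenvalue of $A_{N-1}\cdots A_0$. In that case we put
\begin{equation}\label{G}
K=\|L^{-1}\|,\qquad G=L^{-1}J-\tfrac12J .
\end{equation}

\begin{lem}\label{lin}
Suppose that $L$ is invertible and $|A_i|\le B$ for all $i$.
\begin{itemize}
\item[(a)] $G$ is symmetric.
\item[(b)] $|(L^{-1})_{ij}|\le2K\exp(-\dist(i,j)/4BK)$.
\item[(c)] Suppose that $A_{N-1}\cdots A_0$ is hyperbolic, and that $K\le K_0$ for the sequence and for all its repetitions. Then the $k$-th iterate of a stable vector $v$, and the $k$-th backward iterate of an unstable vector $v$, have norm at most $2K_0e^{-k/4BK_0}|v|$.
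\end{itemize}
\end{lem}

{\bf Proof.} (a) Given $p$, let $b=L^{-1}Jp$ and $a=b-Jp$. Then $a_i=A_{i-1}b_{i-1}$ and $Gp=\frac12(a+b)$. Do the same for $p'$ and sum (\ref{mid}) over $i$. The left side vanishes because the $A_i$ are symplectic.

(b) Let $\eta=1/4BK$. Since $K\ge1/2B$ we have $\eta\le\frac12$. Conjugating $L$ by the weight $e^{\eta\dist(i,j)}$ changes it by an operator of norm at most $B(e^\eta-1)\le1/2K$. So the conjugate has an inverse of norm at most $2K$.

(c) Let $v$ be a stable vector at the index $j$. Its forward orbit, extended by zero, is a summable solution on $\Z$ of $Ly=v\delta_j$. Periodize it with period $lN$, apply (b), and let $l\to\infty$. For an unstable vector use minus its strict backward orbit. \hfill$\Box$

\smallskip

We call a family of orbits {\it uniformly hyperbolic} if they have invariant splittings satisfying exponential estimates with the same constants. The estimates pass to limits of orbits, also when the system converges in the $C^1$ sense. Indeed, the limit subspaces are complementary because no nonzero vector satisfies both estimates along its whole orbit.

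\section{A Franks' lemma for H\"older topologies}\label{s-franks}

Fix $n$ and $B\ge1$. A {\it cycle} is a sequence $f_i$, $i\in\Z/N\Z$, of symplectic maps defined on the ball of radius $1/B$ in $\R^{2n}$, with $f_i(0)=0$ and with first and second derivatives bounded by $B$. We take $A_i=Df_i(0)$ and assume that $L$ is invertible.

Given a large number $\Gamma$ and a sign $\sigma=\pm1$, we write
$$\lambda=\log\Gamma,\qquad\tau=\Gamma^{-3}\lambda^{-3},\qquad\nu=\Gamma^{-3/2}\lambda^{-2},$$
and we define the {\it twist} of a map $\varphi$ at a point $a$ by
$$\tw(\varphi,a)=\min_{|\xi|=1}\sigma\langle J\xi,D\varphi(a)\xi\rangle .$$
A sequence $\varphi=(\varphi_i)$ of symplectic maps defined on $\{|a|\le1/\Gamma\}$ is {\it admissible} if, on this ball,
$$|\varphi_i(a)-a|\le\tau,\qquad|D\varphi_i(a)-I|\le\Gamma^{-4/5},\qquad\tw(\varphi_i,a)\ge-\nu .$$
An {\it orbit} of $\varphi$ is an $N$-periodic sequence in this ball with $a_{i+1}=f_i(\varphi_i(a_i))$. It is non-degenerate if the product of the $N$ derivatives along it does not have the eigenvalue $1$.

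The next theorem says that if $K$ is large, then a very small total twist cannot be applied without causing a bifurcation.

\begin{thm}\label{franks}
There are $K_0$ and $C$, depending only on $n$ and $B$, such that for every cycle with $K\ge K_0$ one can find $\Gamma\ge\sqrt K$, a sign $\sigma$ and weights $q_i\ge0$ with
\begin{equation}\label{q}
\sum_iq_i^3\le C\Gamma^{-3},\qquad\sum_iq_i\le C\lambda^2,
\end{equation}
and with the following property. Let $\varphi^w$ be a $C^1$-continuous family of admissible sequences, parametrized by a cube or a simplex and containing the identity. Suppose that all the orbits of all the $\varphi^w$ are non-degenerate. Then there are orbits $a(w)$ of $\varphi^w$, continuous in $w$, such that for no $w$ do we have
\begin{equation}\label{forbid}
\tw(\varphi^w_i,a_i(w))\ge q_i-\nu\quad\mbox{for all }i .
\end{equation}
\end{thm}

The weights will be realized by means of the following functions of one variable.

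\begin{lem}\label{profile}
Let the $q_i$ satisfy (\ref{q}), with $\Gamma$ large, and let $I_i\subset\R$ be compact intervals or points. There is a smooth function $\chi\ge0$, depending continuously on the $I_i$, such that $\chi\ge q_i-\Gamma^{-2}$ on $I_i$ and
$$\|\chi\|_{C^0}=O(\Gamma^{-1}),\qquad\|\chi\|_{C^{1/2}}=O(\lambda^4),\qquad\int\chi\le\sum_iq_i|I_i|+O(\Gamma^{-3}\lambda^{-8}).$$
In particular $\|\chi\|_{C^\alpha}\to0$ as $\Gamma\to\infty$, for each $\alpha<\frac12$.
\end{lem}

{\bf Proof.} Convolve $\max_i\,(q_i-\lambda^4\dist(t,I_i)^{1/2})_+$ with a fixed smooth probability density supported in $[-\Gamma^{-5},\Gamma^{-5}]$. The $i$-th function in the maximum has integral at most $q_i|I_i|+2\lambda^{-8}q_i^3$. Interpolation gives $\|\chi\|_{C^\alpha}=O(\Gamma^{2\alpha-1}\lambda^{8\alpha})$. \hfill$\Box$

\subsection{Proof of theorem \ref{franks}}

All the estimates are for large $K$ and are uniform in $N$. Let $m=\lceil K\log^2K\rceil$ and define
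$$\|y\|_s=\max_I\Big(\sum_{i\in I}|y_i|^s\Big)^{1/s},$$
where $I$ runs over the arcs of $\Z/N\Z$ with at most $m$ points. By H\"older's inequality,
\begin{equation}\label{holder}
\|y\|_3\le\|y\|_{3/2}\le m^{1/3}\|y\|_3,\qquad\big\|(|y_i||y_i'|)_i\big\|_{3/2}\le\|y\|_3\|y'\|_3 .
\end{equation}
Let $\|\cdot\|_*$ be the operator norm from $\|\cdot\|_{3/2}$ to $\|\cdot\|_3$, and set $\Gamma=\|G\|_*$. Being symmetric, $G$ has a real eigenvalue of modulus at least $K-\frac12$. Testing on its eigenvector gives $\Gamma\ge\frac12Km^{-1/3}$. Therefore
\begin{equation}\label{mG}
\Gamma\ge\sqrt K,\qquad m^{2/3}\le16\,\Gamma\lambda^2,\qquad\|L^{-1}\|_*\le2\Gamma .
\end{equation}

{\it The weights.} Choose $p$ with $\|p\|_{3/2}=1$ and $\|Gp\|_3=\Gamma$. By duality there is $p'$, supported in an arc $I$ of at most $m$ points, with $\sum|p_i'|^{3/2}=1$ and $\langle Gp,p'\rangle=\Gamma$. Let $p''$ be the restriction of $p$ to the $m$-neighborhood of $I$. By lemma \ref{lin}(b) we have $\sum_{\dist(i,j)>m}|G_{ij}|\le1/m$ for each $i$, so $\langle Gp'',p'\rangle\ge\Gamma-1$.

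By polarization, one of the vectors $v=p''\pm p'$ has $|\langle Gv,v\rangle|\ge2(\Gamma-1)$, and its $\ell^{3/2}$-norm is at most $4$. Normalizing, we get a sign $\sigma$ and a vector $u$, supported in an arc of at most $3m$ points, with
\begin{equation}\label{u}
\sum_i|u_i|^{3/2}=1,\qquad\sigma\langle Gu,u\rangle\ge\Gamma/10 .
\end{equation}
We put $q_i=20\,\Gamma^{-1}|u_i|^{1/2}$. Then (\ref{q}) follows from H\"older's inequality and (\ref{mG}).

\smallskip

{\it The response to a force.} Let $\m C=\{p:\max|p_i|\le2\tau\}$. For $p\in\m C$ consider the equations $b_i-Jp_i=f_{i-1}(b_{i-1})$, that is,
\begin{equation}\label{force}
Lb=Jp+\Omega(b),\qquad\Omega(b)_i=f_{i-1}(b_{i-1})-A_{i-1}b_{i-1}.
\end{equation}
By (\ref{mG}) we have $\|p\|_{3/2}\le32\,\Gamma^{-2}\lambda^{-1}$, and by (\ref{holder}) we have $\|D\Omega(b)\xi\|_{3/2}\le B\|b\|_3\|\xi\|_3$. So $b\mapsto L^{-1}(Jp+\Omega(b))$ is a contraction of the ball $\|b\|_3\le128/\Gamma\lambda$, with constant $O(1/\lambda)$. Let $b(p)$ be its fixed point and let $Y(p)=b(p)-\frac12Jp$. The derivative $DY(p)$ is the operator $G$ associated with the matrices $Df_i(b_i(p))$. Hence it is symmetric, and the Neumann series gives
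\begin{equation}\label{DY}
\|DY(p)-G\|_*=O(\Gamma/\lambda).
\end{equation}

{\it The orbits.} If $\varphi$ is admissible, then $a\mapsto y=\frac12(a+\varphi_i(a))$ is an embedding whose image contains the ball of radius $1/2\Gamma$. On that ball define $\Theta_i$ by $\varphi_i(a)-a=J\Theta_i(y)$. Then $|\Theta_i|\le\tau$, and $D\Theta_i$ is symmetric by (\ref{mid}). Since $D\Theta_i=-J(D\varphi_i-I)+O(\Gamma^{-8/5})$, we have, as quadratic forms,
\begin{equation}\label{DT}
\sigma D\Theta_i(y)\ge\tw(\varphi_i,a)-\nu\ge-2\nu .
\end{equation}

The map $\Theta^w\circ Y$ sends $\m C$ into its interior. A fixed point $p$ gives the orbit $a=Y(p)-\frac12Jp$ of $\varphi^w$. If $\pi\ne0$ is fixed by $D\Theta^wDY$, then $DY\pi-\frac12J\pi$ is a periodic solution of the linearized equation along this orbit. It is nonzero, since $D\varphi^w$ sends it to $DY\pi+\frac12J\pi$. Thus, by hypothesis, $I-D\Theta^wDY$ is invertible at every fixed point.

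By compactness and the implicit function theorem, the fixed points form a finite covering of the parameter space. Over the identity there is only $p=0$. So there is a unique fixed point $p(w)$, and it is continuous in $w$. Let $a(w)$ be the corresponding orbit.

\smallskip

{\it The eigenvalue crossing.} At $p(w)$ put
$$Q=\sigma D\Theta^w+3\nu I,\qquad G_1=\sigma DY,\qquad G_2=G_1(I+3\nu G_1)^{-1}.$$
By (\ref{DT}), $Q$ is block diagonal and positive definite. The norm of $\nu G_1$ with respect to $\|\cdot\|_{3/2}$ is $O(\nu m^{1/3}\Gamma)=O(1/\lambda)$. Hence $G_2$ is well defined and symmetric, and by (\ref{DY}) we have $\|G_2-\sigma G\|_*=O(\Gamma/\lambda)$. Moreover
$$I-D\Theta^wDY=(I-QG_2)(I+3\nu G_1).$$
So $1$ is never an eigenvalue of the symmetric operator $Q^{1/2}G_2Q^{1/2}$. At the identity $Q=3\nu I$, and the eigenvalues are $O(1/\lambda)$. By continuity they are less than $1$ for all $w$. This means that $G_2\le Q^{-1}$.

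If (\ref{forbid}) held, then (\ref{DT}) would give $Q_i\ge q_i$ for all $i$. With (\ref{u}) we would obtain
$$\frac\Gamma{10}-O(\Gamma/\lambda)\le\langle G_2u,u\rangle\le\sum_{u_i\ne0}\frac{|u_i|^2}{q_i}=\frac\Gamma{20},$$
which is false for large $K$. \hfill$\Box$

\section{Symplectic maps with stably hyperbolic periodic orbits}\label{s-map}

Let $\dim M=2n$. We fix a riemannian distance and a finite Darboux atlas. A {\it chart centered at $x$} is a translate of a chart of the atlas whose domain contains a ball of fixed radius around $x$. The volume is normalized to be $1$. We shall use that $f\circ\varphi\circ\varphi'$ tends to $f$ in the $C^r$-topology when $\varphi$ and $\varphi'$ tend to the identity.

\subsection{Uniform hyperbolicity}

\begin{thm}\label{hyp-map}
If $1\le r<\frac32$ and $f\in\m F^r(M,\omega)$, then $\Lambda=\overline{\Per(f)}$ is a hyperbolic set.
\end{thm}

{\bf Proof.} In centered charts, each periodic orbit and each repetition of it is a cycle, with $B$ depending only on $f$. By lemma \ref{lin}(c) it is enough to bound $K$. Suppose that there are such cycles with $K$ arbitrarily large, and take $\Gamma$, $\sigma$, $q_i$ from theorem \ref{franks}.

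Embed $M$ in $[-1,1]^k$, with coordinate functions $e_1,\dots,e_k$. There is $c_0>0$ such that $\sum_l(de_l\,\xi)^2\ge c_0|\xi|^2$ in all our charts. The parameter is $w=(s,t)$, where $s\in[0,1]$ and $t=(t_{il})\in[-1,1]^{Nk}$. Let $\chi_l$ be given by lemma \ref{profile} for the points $I_i=\{t_{il}\}$, and let
$$h_l(x)=\sigma sc_0^{-1}\int_{-\infty}^x\chi_l .$$
Let $\theta_l$ move each $x\in M$ along the hamiltonian flow of $e_l$ for the time $h_l(e_l(x))$. This is the time one map of a function of $e_l$, so it is symplectic. Put $\varphi^w=\theta_k\circ\dots\circ\theta_1$. Since $\|h_l\|_{C^r}\to0$ as $\Gamma\to\infty$, all the periodic points of $f\circ\varphi^w$ are hyperbolic.

The map $\varphi^w$ moves points by $O(\Gamma^{-3}\lambda^{-8})$. Write $x^l=\theta_{l-1}\circ\dots\circ\theta_1(x)$. In a chart,
$$D\varphi^w(x)=I+\sigma sc_0^{-1}\sum_l\chi_l(e_l(x^l))\,J\nabla e_l\,\nabla e_l^T+O(\Gamma^{-2}),$$
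and therefore
\begin{equation}\label{twmap}
\tw(\varphi^w,x)\ge s\min_l\chi_l(e_l(x^l))-O(\Gamma^{-2}).
\end{equation}
So the local expressions of $\varphi^w$ are admissible, and theorem \ref{franks} provides orbits $a(w)$. By Brouwer's theorem, the map $t\mapsto\big(e_l(a_i(1,t)^l)\big)_{i,l}$ has a fixed point. There $\chi_l(e_l(a_i^l))\ge q_i-\Gamma^{-2}$ for all $i$ and $l$. Then (\ref{twmap}) gives (\ref{forbid}), a contradiction. \hfill$\Box$

\begin{lem}\label{noper}
Under the same hypotheses, let $W$ be a neighborhood of $\Lambda$. Every $g\in\Diff_\omega(M)$ that is $C^r$-close enough to $f$ has $\Per(g)\subset W$.
\end{lem}

{\bf Proof.} A Weinstein chart identifies the symplectic maps near $f$ with the small closed $1$-forms. So $f$ has a connected neighborhood in $\m F^r(M,\omega)$. For each $N$, the number of fixed points of $g^N$ is finite and constant on it. On the other hand, if $g$ is $C^1$-close to $f$, it has an invariant set in $W$ on which it is conjugate to $f|_\Lambda$. This set accounts for all the fixed points of $g^N$. \hfill$\Box$

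\subsection{Short pseudo-orbits}

The next lemma assumes no hyperbolicity and no separation between the points.

\begin{lem}\label{short}
The following holds for all $P$ larger than a constant depending on $M$. Let $g\in\Diff_\omega(M)$ have first and second derivatives bounded by $P$. Let $x_i$, $i\in\Z/N\Z$, satisfy $N\le P$ and $\dist(g(x_i),x_{i+1})\le P^{-100}$. Then there is $\varphi\in\Diff_\omega(M)$, at $C^{3/2}$-distance at most $1/P$ from the identity, such that $g\circ\varphi$ has a periodic orbit $(z_i)$ with $\dist(z_i,x_i)\le1/P$.
\end{lem}

{\bf Proof.} Divide the indices into the classes generated by the relation $\dist(x_i,x_j)\le P^{-2}$. Each class has diameter at most $1/P$, so we can use translates of a single chart at all its points. Let $\bar x_i$ be the coordinate of $x_i$ in this chart.

Let $g_i$ be the local expressions of $g$ and let $A_i=Dg_i(0)$. After changing $A_0$ by less than $P^{-100}$ among symplectic matrices, $L$ is invertible. Define $\Omega$ as in (\ref{force}), with $g_i$ in place of $f_i$. In the euclidean norm,
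\begin{equation}\label{Om}
|\Omega(b)|=O(P^{-89})\quad\mbox{for }|b|\le3P^{-45}.
\end{equation}
We look for a solution of (\ref{force}) in which nearby points receive the same force $p_i$.

\smallskip

{\it A space of forces.} The symmetric operator $G$ has at most $2nP$ eigenvalues. So there is $\mu\in[P^{36},2P^{36}]$ such that none has modulus in $(\mu,\mu(1+c/P))$, where $c=c(n)>0$. Let $Z$ be the sum of the eigenspaces of modulus greater than $\mu$, and let $G_Z=G|_Z$. Fix an orthonormal basis of $Z$.

Given a linear map $\Phi:Z\to Z^\perp$ with $\|\Phi\|\le1$, consider the matrix of $I+\Phi:Z\to(\R^{2n})^N$. We modify it column by column. If $S$ is the set of entries of a column, we replace each entry $t$ by
$$t-\int_0^t\min\big\{1,\,(2-P^4\dist(t',S))_+\big\}\,dt' .$$
This operation is continuous in $\Phi$ and changes each entry by $O(P^{-3})$. Two entries of a column that differ by at most $P^{-4}$ become equal. The new matrix is $I+\Phi+O(P^{-2})$, so its range $\m H$ is the graph of a map $\Psi=\Phi+O(P^{-2})$ from $Z$ to $Z^\perp$. By the choice of $\mu$,
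$$\|G\Psi G_Z^{-1}\|\le(1+O(P^{-2}))(1+c/P)^{-1}\le1 .$$
Brouwer's theorem gives $\Phi$ with $\Phi=G\Psi G_Z^{-1}$. We fix this $\Phi$.

Call $i$ and $j$ {\it linked} if the $i$-th and $j$-th blocks of rows of $I+\Phi$ differ by at most $P^{-4}$ in each entry. In that case $p_i=p_j$ for all $p\in\m H$.

\smallskip

{\it Separating the other pairs.} Let $s=P^{-52}$. Take $\zeta\in Z$ with independent coordinates, uniform in $[-P^{-46},P^{-46}]$, and put $y=(I+\Phi)\zeta$. Then $|\zeta|\le P^{-45}$. If $i,j$ are in the same class and are not linked, the inequality
\begin{equation}\label{sep}
|(\bar x_i+y_i)-(\bar x_j+y_j)|\ge s
\end{equation}
fails with probability at most $sP^4P^{46}=P^{-2}$. There are fewer than $P^2$ pairs, so we can fix $\zeta$ such that (\ref{sep}) holds for all of them.

\smallskip

{\it Solving the equation.} Let $\pi^0=(I+\Psi)G_Z^{-1}\zeta$. Then $\pi^0\in\m H$, $|\pi^0|=O(P^{-81})$ and $G\pi^0=y$. Let $\Pi$ be the projection onto $Z^\perp$ along $\m H$. It satisfies $\|\Pi\|\le3$ and $\|G\Pi\|\le3\mu$. By (\ref{Om}), the map
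$$b\mapsto(G+\tfrac12J)\big(\pi^0-\Pi J\Omega(b)\big)=y+O(P^{-53})$$
sends the ball $|b|\le3P^{-45}$ into itself, so it has a fixed point $b$. Since $G+\frac12J=L^{-1}J$, this point solves (\ref{force}) with
$$p=\pi^0+(I-\Pi)J\Omega(b)\in\m H,\qquad|p|=O(P^{-81}).$$
Let $z_i$ be the point with coordinate $\bar x_i+b_i-Jp_i$. Then $g(z_i+Jp_i)=z_{i+1}$.

\smallskip

{\it The perturbation.} Consider the open coordinate balls of radius $s/4$ around the $z_i$. If two of them meet, the indices are in the same class, and by (\ref{sep}) they are linked. So $p_i$ is constant on each component of the union of the balls.

On a component containing $z_i$, put $H(x)=\varrho(x)\langle p_i,x-z_i\rangle$. Here $\varrho$ is the indicator function of the union of the balls of radius $s/8$, mollified at the scale $s/16$. The component has diameter at most $Ps$, so $|D^lH|=O(P^{-80}s^{1-l})$ for $l\le3$. Hence $\|H\|_{C^{5/2}}=O(P^{-2})$. The time one map $\varphi$ of $H$ sends each $z_i$ to $z_i+Jp_i$. \hfill$\Box$

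\subsection{Random perturbations}

\begin{prop}\label{full}
If $1\le r<1+\frac1{200}$ and $f\in\m F^r(M,\omega)$, then $\Lambda=M$.
\end{prop}

The proof takes up this subsection. Suppose that $\Lambda\ne M$. As $\Lambda$ is hyperbolic, there is a continuous quadratic form $\m Q$ on $TM$ with $\m Q(Df\,v)-\m Q(v)\ge2|v|^2$ over $\Lambda$. Choose an open set $W'\supset\Lambda$, whose complement $\Sigma$ has positive volume, such that
\begin{equation}\label{lyap}
\m Q(Dg\,v)-\m Q(v)\ge|v|^2\quad\mbox{over }W'
\end{equation}
for all $g$ that are $C^1$-close to $f$. Choose an open set $W\supset\Lambda$ with $\overline W\subset W'$. We shall contradict lemma \ref{noper}.

Fix $r-1<\gamma_1<\gamma_2<\frac1{200}$. For a scale $R\to0$ put
$$\kappa=R^{\gamma_1},\qquad T=\lfloor R^{-2\gamma_2}\rfloor,\qquad\delta=\frac{\kappa}{\sqrt T\log T}.$$
Below, $c$, $C$ and $C_j$ are positive constants independent of $R$. We have
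\begin{equation}\label{scales}
\kappa R^{1-r}\to0,\qquad RT^{100}\to0,\qquad T\delta^2/\kappa^2\to0,\qquad\delta T\ge R^{-c}.
\end{equation}

Let $\ell_1,\dots,\ell_d$ be linear forms on $\R^{2n}$ whose squares are a basis of the quadratic forms. Then
$$S(\alpha)=(I+\alpha_dJ\nabla\ell_d\nabla\ell_d^T)\cdots(I+\alpha_1J\nabla\ell_1\nabla\ell_1^T)$$
is a diffeomorphism from a neighborhood of $0\in\R^d$ onto a neighborhood of $I$ in the symplectic group.

Take a maximal $R$-separated subset of $\Sigma$ and call its points {\it centers}. To the centers attach independent random vectors $(\alpha,\beta)\in\R^{2d}$ with density $\kappa^{-2d}\psi((\alpha,\beta)/\kappa)^2$, where $\psi\ge0$ is a fixed smooth function with compact support. We denote the whole sample by $w$. In a chart centered at each center consider the hamiltonians
$$\varrho(x/R)\big(\tfrac12\alpha_j\ell_j(x)^2+R\beta_j\ell_j(x)\big),\qquad j=1,\dots,d.$$
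The cutoff $\varrho$ is fixed, and $\varrho(x/R)=1$ within distance $3R$ of the center. Compose their time one maps in the order of $j$.

Color the centers with a bounded number of colors, so that the supports of each color are disjoint. Compose the maps of all the centers, one color after another. Call the result $\varphi^w$ and put $g_w=f\circ\varphi^w$. The map $\varphi^w$ moves points by $O(\kappa R)$, and its $C^r$-distance to the identity is $O(\kappa R^{1-r})$. The first two derivatives of $g_w$ are bounded by $1/R$. The germ of $g_w$ at a point depends only on the centers within distance $CR$ of it.

Fix $x_0\in M$ and a lagrangian subspace $E_0\subset T_{x_0}M$. Let $x_k$ and $E_k$ be their iterates under $g_w$, and let $v_k$ denote the iterates of a vector $v_0\in E_0$. A time $k$ is {\it active} if $x_k\in\Sigma$. Let $n_k$ be the number of active times in $[0,k)$.

\begin{lem}\label{expand}
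There is $C_1$ such that the following holds with probability $1-o(1)$, uniformly in $(x_0,E_0)$. For all $v_0\in E_0$ and all $k\le k'\le T$, with $k$ not earlier than the first active time,
\begin{equation}\label{exp}
|v_k|\le R^{-C_1}e^{-\delta(n_{k'}-n_k)}|v_{k'}| .
\end{equation}
\end{lem}

{\bf Proof.} {\it Independence.} No center is within distance $CR$ of the orbit at two different times in $[0,T)$. Otherwise $f$ would have a periodic $O(R)$-pseudo-orbit of length at most $T$ passing near $\Sigma$. By (\ref{scales}), lemma \ref{short} with $P=T$ would then contradict lemma \ref{noper}. So the centers used at time $k$ are determined by the past and have not been used before. The law of the orbit and of its derivatives is therefore unchanged if we draw a new independent sample $w_k$ at each time $k$. We do so.

Let $k$ be active and select, by a fixed rule, a center within distance $R$ of $x_k$. Fix all the random variables except the vector $(\alpha,\beta)$ of this center in $w_k$. The point $z^1$ and the lagrangian $E$ that enter the map of this center are then fixed. Near $z^1$ that map is a product of shears and has derivative $S(\alpha)$. The successive images of $z^1$ are
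$$z^{j+1}=z^j+Ru_jJ\nabla\ell_j,\qquad u_j=\beta_j+\alpha_j\ell_j(z^j)/R .$$
The change of variables $(\alpha,\beta)\mapsto(\alpha,u)$ is triangular with jacobian $1$. It and its inverse have derivatives bounded independently of $R$ near the origin. The rest of the orbit depends on $u$ only.

\smallskip

{\it No strong contraction.} Fix also $u$ and $k'>k$. The derivative $U$ from $z^{d+1}$ to $x_{k'}$ is a fixed symplectic matrix. By its singular value decomposition there is a lagrangian $F$ with $|U\xi|\ge|\pi_F\xi|$ for all $\xi$, where $\pi_F$ is the orthogonal projection.

The function $\alpha\mapsto\det(\pi_FS(\alpha)|_E)$ is a polynomial of bounded degree. It is not zero, because the lagrangians transversal to $F^\perp=JF$ are dense. By compactness in $(E,F)$, its norm is bounded below. By the Remez inequality, its modulus is less than $\theta$ on a subset of the unit ball of measure $O(\theta^c)$. Off this set we have $|v_k|\le C\theta^{-1}|v_{k'}|$ for all $v_0\in E_0$. Integrating in $u$, the probability of failure is $O(\kappa^{-2d}\theta^c)$. Take for $\theta$ a large power of $R$ and sum over $k,k'$. With probability $1-o(1)$,
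\begin{equation}\label{weak}
|v_k|\le R^{-C}|v_{k'}|\quad\mbox{for all active }k\mbox{ and all }k\le k'\le T .
\end{equation}

{\it Change of measure.} At each active time let $D$ be the symplectic matrix equal to $e^\delta$ on $E$ and to $e^{-\delta}$ on $JE$. Replace $\alpha$ by $S^{-1}(S(\alpha)D)$, keeping $u$ and the variables of the other centers. This does not change the $x_k$ or the $E_k$, and it multiplies $v_k$ by $e^{\delta n_k}$. So if the old sample satisfies (\ref{weak}), the new one satisfies (\ref{exp}) for active $k$.

In the variables $(\alpha,\beta)$ the substitution is $O(\delta)$-close to the identity in the $C^1$ sense. It thus changes the square root of the density by $O(\delta/\kappa)$ in $L^2$. It depends on the past only through $(x_k,E_k)$, which is the same for both samples. Hence the conditional law of the new $w_k$, given the past, has Hellinger affinity $1-O(\delta^2/\kappa^2)$ with the law of the old one. Integrating one time after another, the two joint laws have affinity $1-O(T\delta^2/\kappa^2)=1-o(1)$. Their distance in total variation is then $o(1)$. So (\ref{exp}) holds for all active $k$ with probability $1-o(1)$.

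\smallskip

{\it Inactive times.} Let $k<k'$ with $k$ inactive. Let $k_0$ be the last active time before $k$. Let $k_1$ be the first active time in $(k,k']$, or $k'$ if there is none. Summing (\ref{lyap}) over the times in $(k_0,k_1)$ gives $|v_k|\le C(|v_{k_0}|+|v_{k_1}|)$. Since $n_{k_0}+1=n_k=n_{k_1}$, we obtain (\ref{exp}) after increasing $C_1$. \hfill$\Box$

\smallskip

{\bf Proof of proposition \ref{full}.} Each $g_w$ preserves the volume, so the mean of $n_T$ over $x_0$ is $T\operatorname{vol}(\Sigma)$. Choose $E_0$ measurably in $x_0$. By lemma \ref{expand} and Fubini's theorem there are a map $g=g_w$ and a set of points $x_0$, of volume at least $c$, for which $n_T\ge cT$ and (\ref{exp}) holds.

Move the origin of time to a moment where $n_k=\lfloor n_T/2\rfloor$. This gives a set $X$ of volume at least $c/T$ such that each $x\in X$ has a lagrangian $E(x)$ and an interval $[-T_-(x),T_+(x)]\subset[-T,T]$ on which (\ref{exp}) holds. Now $n_k$ is counted with sign from $n_0=0$, and $|n_k|\ge cT$ at both ends of the interval.

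Let $\epsilon$ be a large power of $R$, to be chosen below. Partition the bundle of lagrangians into $O(\epsilon^{-C})$ pieces of diameter $\epsilon$, and apply Poincar\'e recurrence for $g^{2T}$ to the part of $X$ of largest volume. We find $x$ and $x'=g^N(x)$ in $X$, with $2T\le N\le R^{-C}$, such that $(x,E(x))$ and $(x',E(x'))$ are $\epsilon$-close.

Consider the points $g^k(x')$ for $-T_-(x')\le k<0$, followed by the points $g^k(x)$ for $0\le k\le T_+(x)$, with their lagrangians $E_k$ and their numbers $n_k$. Let $g_k$ be the expressions of $g$ in centered charts. Then $g_k(0)=0$, except that $g_{-1}(0)=O(\epsilon)$. Let $A_k=Dg_k(0)$, except that we change $A_{-1}$ by $O(\epsilon)$ among symplectic matrices so that $A_{-1}E_{-1}=E_0$.

For this sequence (\ref{exp}) holds with $3C_1$ in place of $C_1$. This bounds the backward products on the $E_k$. The symplectic form makes $\R^{2n}/E_k$ dual to $E_k$, so the forward products on the quotients obey the same bound.

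To solve $y_{k+1}-A_ky_k=F_k$, first solve in the quotients, forward from zero at the left end. Lift this solution to the spaces $JE_k$. Then solve for the remaining part in the $E_k$, backward from zero at the right end. In the norm $\|y\|=\max_ke^{\delta|n_k|}|y_k|$, this defines a linear solution operator $\m S$ with
$$\|\m S\|\le CT^2R^{-6C_1}\le R^{-C_2},$$
where $C_2$ does not depend on the choice of $\epsilon$.

For $F_k(y)=g_k(y_k)-A_ky_k$ we have $\|F(y)\|\le C(\epsilon+R^{-1}\|y\|^2)$. If $\epsilon=R^{2C_2+3}$, then $\m S\circ F$ sends the ball $\|y\|\le\sqrt\epsilon$ into itself. A fixed point is an orbit segment of $g$ that passes within $O(\sqrt\epsilon)$ of $\Sigma$. Its endpoints are within $Ce^{-c\delta T}$ of $g^{N-T_-(x')}(x)$ and of $g^{T_+(x)}(x)$.

Join the endpoints by the orbit of $x$. We obtain a periodic pseudo-orbit of $g$ of length $N\le R^{-C}$. By (\ref{scales}), its errors are smaller than any fixed power of $R$. Lemma \ref{short}, with $P$ a large power of $1/R$, gives a periodic point of $f\circ\varphi^w\circ\varphi$ outside $W$. As $R\to0$ this map tends to $f$ in the $C^r$-topology, which contradicts lemma \ref{noper}. \hfill$\Box$

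\subsection{Proof of theorem \ref{A}}

That (c) implies (a) is Anosov's theorem. That (b) implies (c) follows from theorem \ref{hyp-map} and proposition \ref{full}.

Assume (a). By theorem \ref{KS}(a), every map near $f$ has finitely many periodic points of each period. Suppose that some $g$ near $f$ has a non-hyperbolic point $x$ of minimal period $N$, and let $A=Dg^N(x)$ in a centered chart.

There are symplectic matrices $A'$ arbitrarily close to $A$ with a root of unity as an eigenvalue. If $1$ or $-1$ is an eigenvalue, take $A'=A$. Otherwise the semisimple part of $A$ equals $e^{\theta j}$ on the real generalized eigenspace of some pair $e^{\pm i\theta}$. Here $j$ is an infinitesimally symplectic complex structure commuting with $A$, and we multiply $A$ by $e^{tj}$ on that subspace.

Cut off the generating function of $g^{-N}\circ A'$ at a small scale $s$. This gives a symplectic map $\varphi$, supported near $x$, such that $(g\circ\varphi)^N=A'$ near $x$. Its $C^r$-distance to the identity is $O(s^{2-r}+|A'-A|s^{1-r})$, which is small if we choose first $s$ and then $A'$. But $g\circ\varphi$ has a segment of periodic points of one period. This contradiction proves (b). \hfill$\Box$

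\section{Geodesic flows with stably hyperbolic closed orbits}\label{s-geo}

In this section $M$ is a closed manifold of dimension $n+1\ge2$, with a fixed smooth embedding in $\R^k$.

\begin{thm}\label{hyp-geo}
Let $2\le r<\frac52$ and $g_0\in\m G^r(M)$. There is a $C^\infty$-neighborhood $\m V$ of $g_0$ such that the closed orbits of the geodesic flows of all the metrics in $\m V$ form a uniformly hyperbolic family.
\end{thm}

A perturbation of the metric is not local in the phase space: it acts on every strand of the geodesic that crosses its support. We handle this in lemma \ref{curves}, using the fact that strands which meet at a large angle stay close only for a short time. The constants below depend on finitely many derivatives of the metric, so they are uniform for $g$ in a suitable $\m V$.

\subsection{Conformal perturbations}

Fix a small $\iota>0$. Cut a closed geodesic $\gamma$ of $g$, or a repetition of it, into $N$ arcs of equal length $t_*\in[\iota/2,\iota]$. Along the $i$-th arc take Fermi coordinates $(t,x)\in[0,t_*]\times\R^n$, with dual coordinates $(p_t,p)$.

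Near the lift of $\gamma$, the covectors of norm $e^v$ are given by $p_t=-h(t,x,p,v)$, where $h$ is smooth and $h(t,0,0,v)=-e^v$. For a function $V$ on $M$, the geodesics of $e^{-2\sigma V}g$, parametrized by $t$, are the orbits of the flow $\phi^V_t$ of the hamiltonian
$$h^V(t,x,p)=h(t,x,p,-\sigma V(t,x)).$$
Let $f_i$ be $\phi^0_{t_*}$ followed by the orthogonal change to the coordinates of the next arc. Then $(f_i)$ is a cycle. Put $\varphi_i^V=(\phi^0_{t_*})^{-1}\circ\phi^V_{t_*}$. The orbits of $\varphi^V$, in the sense of section \ref{s-franks}, are closed geodesics of $e^{-2\sigma V}g$, possibly iterated.

Suppose that $K$ is large, and take $\Gamma$, $\sigma$, $q_i$ from theorem \ref{franks}. We shall use restrictions to $M$ of smooth functions on $\R^k$ satisfying
\begin{equation}\label{V}
\begin{gathered}
\|V\|_{C^1}\le C\Gamma^{-3}\lambda^{-8},\qquad\|V\|_{C^2}\le C\Gamma^{-1},\\
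\|V\|_{C^{5/2}}\le C\lambda^4,\qquad D^2V\ge-C\nu/\lambda .
\end{gathered}
\end{equation}
These conditions are convex, and they imply that $\|V\|_{C^r}\to0$ as $\Gamma\to\infty$.

For $\xi=(\xi_1,\xi_2)\in\R^{2n}$ let $X_i(t)\xi$ be the normal Jacobi field along the $i$-th arc with initial data $\xi$. It differs from $\xi_1+t\xi_2$ by $O(\iota^2)(|\xi_1|+t_*|\xi_2|)$. Hence, for small $\iota$, there is $c>0$ such that
\begin{equation}\label{jac}
\int_E|X_i(t)\xi|^2dt\ge c|\xi|^2\quad\mbox{whenever }E\subset[0,t_*]\mbox{ and }|E|\ge t_*/2 .
\end{equation}
For a curve $z(t)=(t,x(t))$ near the $i$-th arc, define the quadratic form
$$S_i(V,z)(\xi)=\int_0^{t_*}\partial_x^2V(z(t))\big(X_i(t)\xi,X_i(t)\xi\big)\,dt .$$

\begin{lem}\label{adm}
Let $V$ satisfy (\ref{V}), let $|a|\le1/\Gamma$, and let $z$ be the perturbed geodesic arc with initial condition $a$. Then
$$\sigma\langle J\xi,D\varphi^V_i(a)\xi\rangle=S_i(V,z)(\xi)+O(\Gamma^{-2})|\xi|^2 ,$$
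and $\varphi^V$ is admissible.
\end{lem}

{\bf Proof.} The difference $h^V-h^0$ is $\sigma V$ times a smooth function of $(t,x,p,V)$ that equals $1$ at $(t,0,0,0)$. So the two orbits of $a$ stay $O(\|V\|_{C^1})$-close to each other and $O(1/\Gamma)$-close to $0$. The hessians of the two hamiltonians along them differ by $\sigma(\partial_x^2V\oplus0)+O(\Gamma^{-2})$. Variation of constants, together with $U^{-1}J=JU^T$ for symplectic $U$, gives
$$D\varphi_i^V(a)=I+\sigma J\int_0^{t_*}X_i^T\,\partial_x^2V(z(t))\,X_i\,dt+O(\Gamma^{-2}).$$
Both assertions follow from this formula and (\ref{V}). \hfill$\Box$

\subsection{Convex functions along many geodesics}

Consider the $N$-tuples $z=(z_i)$ in which $z_i$ is an arc as in lemma \ref{adm}, for some $|a_i|\le1/\Gamma$ and some smooth $V$ with $\|V\|_{C^1}\le\tau$. Let $\m Z$ be their closure in the $C^1$-topology. It is compact by the Arzel\`a--Ascoli theorem. Each curve of each $z\in\m Z$ is $O(\tau)$-close in the $C^1$ sense to a geodesic arc of $g$.

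\begin{lem}\label{curves}
For every $z\in\m Z$ there is $V$ satisfying (\ref{V}), with a uniform constant, such that $S_i(V,z_i)>q_i-\nu/2$ as quadratic forms, for all $i$.
\end{lem}

{\bf Proof.} Let $\ell=\Gamma^{-3/2}\lambda^{-5}$, so that $\tau\le\ell$, $\ell^2\lambda^2=\Gamma^{-3}\lambda^{-8}$ and $\ell\lambda^2=\nu/\lambda$. Distances and angles are measured in $\R^k$. Define
$$\vartheta_{ij}(t)=\sup\big\{\sin\angle(\dot z_i(t),\dot z_j(s))\ :\ |z_i(t)-z_j(s)|\le\sqrt k\,\ell\big\},$$
with $\sup\emptyset=0$. We claim that
\begin{equation}\label{cross}
\int_0^{t_*}\vartheta_{ij}(t)\,dt=O(\ell).
\end{equation}

Let $\vartheta=\sup_t\vartheta_{ij}(t)$. We may assume that $\vartheta/\ell$ exceeds a large constant. Replace the two curves by the nearby geodesics of $g$, which changes distances and angles by $O(\ell)$. Parametrize the first by arc length, and let $u$ be its transversal part in Fermi coordinates along an extension of the second.

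At some time $t_0$ we have $|u(t_0)|=O(\ell)$ and $|\dot u(t_0)|\ge c\vartheta$. The Christoffel symbols vanish on the axis, so $|\ddot u|\le C|u|$. For small $\iota$ this gives
$$|u(t)|\ge\tfrac12|\dot u(t_0)||t-t_0|-2|u(t_0)| .$$
Thus $\vartheta_{ij}$ vanishes outside an interval of length $O(\ell/\vartheta)$, and (\ref{cross}) follows.

Call a pair $(i,t)$ {\it good} if $\sum_jq_j\vartheta_{ij}(t)\le C_0\ell\lambda^2$. By (\ref{cross}) and (\ref{q}) we can fix $C_0$ such that, for each $i$, the good times have measure at least $t_*/2$.

Divide $\R^k$ into cubes of side $\ell$, and call a cube good if it contains $z_i(t)$ for some good pair. For each good cube $\Delta$ choose such a pair. Let $e$ be the unit vector along $\dot z_i(t)$, and put $\vartheta_j=\vartheta_{ij}(t)$. Let $u_1,\dots,u_{k-1}$ be orthonormal coordinates on $e^\perp$, vanishing at the center of $\Delta$.

The times at which $z_j$ is in $\Delta$ lie in an interval of length $O(\ell)$, on which $\dot z_j$ varies by $O(\ell)$. So $u_l(z_j\cap\Delta)$ lies in an interval $I_{jl}$ of length $O(\ell\vartheta_j+\ell^2)$. Let $\chi_l$ be given by lemma \ref{profile} for these intervals. Since the chosen pair is good,
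$$\int\chi_l=O(\ell^2\lambda^2).$$

Define $h_l$ by $h_l''=\chi_l$ and $h_l(0)=h_l'(0)=0$. The function $V_\Delta=\sum_lh_l(u_l)$ is convex. On the doubled cube it satisfies $|V_\Delta|=O(\ell^3\lambda^2)$ and $|DV_\Delta|=O(\ell^2\lambda^2)$. Let $\varrho_\Delta\ge0$ be a cutoff at the scale $\ell$, equal to $1$ on $\Delta$ and supported in the doubled cube. Put $V=\sum_\Delta\varrho_\Delta V_\Delta$, summing over the good cubes. The supports have bounded overlap, so
$$D^2V=\sum_\Delta\varrho_\Delta D^2V_\Delta+O(\nu/\lambda).$$
This gives all of (\ref{V}) except the H\"older bound. For that bound, the variation of the $\chi_l$ contributes $O(\lambda^4)$. The variation of all the other factors contributes $O(\Gamma^{-1}\ell^{-1/2})=o(1)$.

Now let $(j,t)$ be good, so that $z_j(t)$ lies in a good cube $\Delta$. Let $e'$ be the unit vector along $\dot z_j(t)$. At this point,
$$D^2V_\Delta(\eta,\eta)\ge(q_j-\Gamma^{-2})\big(|\eta|^2-\langle\eta,e\rangle^2\big).$$
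Replacing $e$ by $e'$ costs at most $O(q_j\vartheta_j+\Gamma^{-2})|\eta|^2=O(\nu/\lambda)|\eta|^2$. The vectors $\eta$ tangent to $\{t=\mbox{const}\}$ make an angle with $e'$ that is bounded below. Hence $\partial_x^2V\ge cq_j-O(\nu/\lambda)$ at the good times of $z_j$, while $\partial_x^2V\ge-O(\nu/\lambda)$ at all times. By (\ref{jac}), $S_j(V,z_j)\ge c'q_j-O(\nu/\lambda)$ with a uniform $c'>0$. The function $V/c'$ has the required properties. \hfill$\Box$

\subsection{Proof of theorem \ref{hyp-geo}}

Shrink $\m V$ so that $e^{-2\sigma V}g\in\m G^r(M)$ whenever $g\in\m V$ and $\|V\|_{C^r}$ is less than a fixed constant. By lemma \ref{lin}(c) it suffices to show that $K$ cannot be large.

The conclusion of lemma \ref{curves} is an open condition on $z$. By compactness there are functions $V_1,\dots,V_s$ satisfying (\ref{V}), and a continuous partition of unity $\rho_1,\dots,\rho_s$ on $\m Z$, such that $V_l$ satisfies that conclusion at every $z$ with $\rho_l(z)>0$.

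For $w$ in the simplex $\{w_l\ge0,\ \sum w_l\le1\}$ put $V_w=\sum w_lV_l$. The sequences $\varphi^{V_w}$ are admissible by lemma \ref{adm}. Their orbits are hyperbolic closed geodesics, so they are non-degenerate. Theorem \ref{franks} gives a continuous family of orbits, and hence a continuous map $w\mapsto z(w)\in\m Z$.

By Brouwer's theorem there is $w$ with $w_l=\rho_l(z(w))$ for all $l$. As $S_i$ is linear in $V$, we get $S_i(V_w,z_i(w))>q_i-\nu/2$ for all $i$. By lemma \ref{adm} this implies (\ref{forbid}), a contradiction. \hfill$\Box$

\subsection{Proof of theorem \ref{B}}

Again (c) implies (a) by Anosov's theorem.

Assume (b), and take Kupka--Smale metrics $g_j\to g$ in the $C^\infty$-topology. By theorem \ref{hyp-geo}, their closed orbits are uniformly hyperbolic for large $j$, with constants independent of $j$. By theorem \ref{CM} their geodesic flows are Anosov. These flows preserve a volume, so their closed orbits are dense. Thus every orbit of $g$ is a limit of orbits from a uniformly hyperbolic family, and (c) holds.

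Assume (a), and suppose that (b) fails. Fix a Kupka--Smale metric $g_1$ in an open stability neighborhood of $g$. Some metric in this neighborhood has a non-hyperbolic closed geodesic. By theorem \ref{KT}, uncountably many pairs $e^{\pm i\theta}$, with $\theta/\pi$ irrational, occur as the eigenvalues of closed geodesics of metrics in the neighborhood.

An orbit equivalence conjugates each of these Poincar\'e maps to the Poincar\'e map of a closed geodesic of $g_1$, or to its inverse. That geodesic is not hyperbolic, because the fixed point index of the second iterate is $+1$ and not $-1$. So it is elliptic, and by theorem \ref{Nai} it has the same eigenvalues. But $g_1$ has only countably many closed geodesics. This contradiction proves (b). \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{Al} G. Alberti, \emph{A Lusin type theorem for gradients}, J. Funct. Anal. \textbf{100} (1991).

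\bibitem{AMB} S. Aubry, R. S. MacKay and C. Baesens, \emph{Equivalence of uniform hyperbolicity for symplectic twist maps and phonon gap for Frenkel--Kontorova models}, Phys. D \textbf{56} (1992).

\bibitem{CT} J. M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. \textbf{34} (1973).

\bibitem{C} G. Contreras, \emph{Geodesic flows with positive topological entropy, twist maps and hyperbolicity}, Ann. of Math. \textbf{172} (2010).

\bibitem{CM} G. Contreras and M. Mazzucchelli, \emph{Proof of the $C^2$-stability conjecture for geodesic flows of closed surfaces}, Duke Math. J. \textbf{173} (2024); arXiv:2109.10704.

\bibitem{CO} G. Contreras and F. Oliveira, \emph{$C^2$ densely the 2-sphere has an elliptic closed geodesic}, Ergodic Theory Dynam. Systems \textbf{24} (2004).

\bibitem{CP} G. Contreras and G. Paternain, \emph{Genericity of geodesic flows with positive topological entropy on $S^2$}, J. Differential Geom. \textbf{61} (2002).

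\bibitem{CoP} J. Correa and E. R. Pujals, \emph{H\"older stability for $C^r$ central translations}, arXiv:1412.4830.

\bibitem{CPZ} D. Cristofaro-Gardiner, R. Prasad and B. Zhang, \emph{Periodic Floer homology and the smooth closing lemma for area-preserving surface diffeomorphisms}, arXiv:2110.02925.

\bibitem{F} J. Franks, \emph{Necessary conditions for stability of diffeomorphisms}, Trans. Amer. Math. Soc. \textbf{158} (1971).

\bibitem{Ga} C. Gao, \emph{A proof of the $C^r$ closing lemma and stability conjecture}, arXiv:2206.02974.

\bibitem{Go} N. Gourmelon, \emph{Steps towards a classification of $C^r$-generic dynamics close to homoclinic points}, arXiv:1410.1758.

\bibitem{K} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES \textbf{51} (1980).

\bibitem{KT} W. Klingenberg and F. Takens, \emph{Generic properties of geodesic flows}, Math. Ann. \textbf{197} (1972).

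\bibitem{M82} R. Ma\~n\'e, \emph{An ergodic closing lemma}, Ann. of Math. \textbf{116} (1982).

\bibitem{M88} R. Ma\~n\'e, \emph{A proof of the $C^1$ stability conjecture}, Publ. Math. IH\'ES \textbf{66} (1988).

\bibitem{Ma} J. Mather, \emph{Characterization of Anosov diffeomorphisms}, Indag. Math. \textbf{30} (1968).

\bibitem{Mi} J. A. G. Miranda, \emph{Positive topological entropy for magnetic flows on surfaces}, Nonlinearity \textbf{20} (2007).

\bibitem{Na} V. A. Naishul, \emph{Topological invariants of analytic and area-preserving mappings and their application to analytic differential equations in $\mathbb C^2$ and $\mathbb CP^2$}, Trudy Moskov. Mat. Obshch. \textbf{44} (1982).

\bibitem{N} S. Newhouse, \emph{Quasi-elliptic periodic points in conservative dynamical systems}, Amer. J. Math. \textbf{99} (1977).

\bibitem{PS} J. Palis and S. Smale, \emph{Structural stability theorems}, Proc. Sympos. Pure Math. \textbf{14} (1970).

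\bibitem{P} E. R. Pujals, \emph{Some simple questions related to the $C^r$ stability conjecture}, Nonlinearity \textbf{21} (2008).

\bibitem{R} R. C. Robinson, \emph{Generic properties of conservative systems}, Amer. J. Math. \textbf{92} (1970).

\bibitem{S} J. Schenker, \emph{Eigenvector localization for random band matrices with power law band width}, Comm. Math. Phys. \textbf{290} (2009).

\bibitem{T} S. Tikhomirov, \emph{H\"older shadowing on finite intervals}, Ergodic Theory Dynam. Systems \textbf{35} (2015); arXiv:1106.4053.

\end{thebibliography}

\end{document}
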